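\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defin}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\title{\textbf{Newhouse Sets of Full Dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider an unfolding, with $d\ge2$ parameters, of a homoclinic tangency of a dissipative non-resonant saddle on a surface, and assume that the Jacobian of the saddle varies along the tangency locus. We prove that the maps with infinitely many sinks form a set of Hausdorff dimension $d$. The previous lower bound was $d-\frac12$. The same argument gives full dimension in:
\begin{itemize}
\item[-] the real quadratic H\'enon family,
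\item[-] the spaces of real polynomial maps of the plane,
\item[-] every unfolding of a strong homoclinic tangency on a surface. For two parameters this proves the surface case of a conjecture of Benedicks, Martens and Palmisano.
\end{itemize}
\end{abstract}

\section{Introduction}

A sink is the simplest attractor, and yet a surface diffeomorphism can have infinitely many of them. Newhouse \cite{N} and Robinson \cite{Ro} found this behavior on locally residual sets of parameters in unfoldings of dissipative homoclinic tangencies. A residual set can be very thin, and the actual size of the \emph{Newhouse set}
$$NH=\{p:\ f_p\text{ has infinitely many sinks}\}$$
of a family $(f_p)$ is a central question in the program of Palis \cite{Pa}. We determine its Hausdorff dimension.

Let $(f_p)$ be a $C^\infty$ family, with $d\ge 2$ parameters, of diffeomorphisms from an open subset of a surface onto their images. Suppose that $f_{p_0}$ has a periodic saddle $P$ with eigenvalues $|\lambda|<1<|\mu|$, where $|\lambda\mu|<1$, and that $P$ has a quadratic homoclinic tangency which unfolds with non-zero speed. The tangency persists along a hypersurface $\Sigma\ni p_0$. We call $P$ \emph{non-resonant} if it satisfies Sternberg's finitely many conditions for $C^4$ linearization.

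\paragraph{Theorem A.} \emph{If $P$ is non-resonant and the restriction of $\lambda\mu$ to $\Sigma$ has non-zero derivative at $p_0$, then $NH\cap U$ has Hausdorff dimension $d$ for every neighborhood $U$ of $p_0$.}

\medskip
The hypotheses are explicit, and the family is never perturbed. Benedicks, Martens and Palmisano \cite{BMP} conjectured that each $d$-dimensional unfolding of what they call a strong homoclinic tangency contains a codimension two lamination of Newhouse parameters with Hausdorff dimension $d$. When $d=2$ their laminations are sets homeomorphic to $\R\setminus\mathbb Q$.

\paragraph{Theorem B.} \emph{In every $d$-parameter unfolding, in the sense of \cite{BMP}, of a strong homoclinic tangency on a surface, $NH$ has Hausdorff dimension $d$. If $d=2$, then $NH$ contains a set of Hausdorff dimension $2$ which is homeomorphic to $\R\setminus\mathbb Q$.}

\paragraph{Theorem C.} \emph{The set of real parameters $(a,b)$ for which the H\'enon map $(x,y)\mapsto(a-x^2-by,x)$ has infinitely many sinks has Hausdorff dimension $2$ in every neighborhood of $(2,0)$. For every $D\ge2$, the Newhouse set has full dimension in the space of real polynomial maps of $\R^2$ of degree at most $D$.}

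\medskip
Tedeschini-Lalli and Yorke \cite{TY} showed in a model that infinitely many \emph{simple} sinks, those which pass only once near the tangency, occur with probability zero. Wang \cite{W} proved that the corresponding dimension is positive and at most $\frac12$. Gorodetski and Kaloshin \cite{GK} extended the measure zero result to sinks of bounded cyclicity. Berger and De Simoi \cite{BDS} proved that $\dim_H NH\ge\frac12$ in generic one-parameter unfoldings, which gives $d-\frac12$ by slicing, and they asked whether this is optimal. Our sinks are far more complex than the ones in these works.

In other settings infinitely many sinks can be typical in the sense of Kolmogorov \cite{Be,BB2}, but those results do not cover surface diffeomorphisms. Mints and Turaev \cite{MT} obtain, by perturbation, a dense set of smooth families for which $NH$ has interior points. That says nothing about a given family such as the H\'enon family.

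\bigskip
\emph{Outline of the method.} Suppose that an orbit passes a fold and then makes a hyperbolic excursion with expansion $D$. It closes up to a sink in parameter windows of width $D^{-2}$ which are about $D^{-1}$ apart. This is the origin of the number $\frac12$. Now replace the fold by a \emph{flat} one: an iterate which folds a box of size $e^{-n}$ into a set of size $e^{-F}$, with $F\gg n$. For $D\approx e^F$ the windows become almost as wide as their spacing.

A flat fold can be used only once, at one scale. To make a new one, an orbit has to pass near many critical points in a row, and each passage is a condition on the parameter. The main point of this paper is that \emph{$k^5$ such conditions can be imposed for the price of $O(k)$}. Orbits which arrive at a fold with different pasts see different critical points. We select $k^5$ pasts, labelled by five letters, for which the critical points and the critical values are tensors of bounded rank (Section 4). A single composition of $O(k)$ quadratic polynomials then sends each critical value to the next critical point (Section 3), and $O(k)$ flat folds are enough to realize this composition. So a system of flat folds reproduces itself, with a sink as a by-product, and the loss of parameters is very small (Section 5). The first system is found inside the given family by means of a tower of saddle-nodes (Section 6).

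Several ingredients have precedents. Chains of critical passages were used to construct wandering domains in \cite{CV,KS,BB1}. Compositions of quadratic maps appear as renormalizations in \cite{Be2}. Computing products by commutators goes back to \cite{Ba,BOC}. Our parameter selection is a variant of the games in \cite{Ch,BFS,Y}. Transition maps of saddle-nodes are classical \cite{DRV,IL}, and Shishikura \cite{Sh} used iterated parabolic bifurcations to reach full dimension in complex dynamics.

\bigskip
Some questions remain open. We do not decide whether $NH$ has measure zero. For $d>2$ we obtain the conjectured dimension but not the laminated structure. The proof needs two parameters and is written for surfaces only.

\section{Preliminaries}

Until the last section there are two parameters. We work in a linearizing chart of $P$, which depends on $p$, where
$$f_p(x,y)=(\mu x,\lambda y),\qquad |x|,|y|\le 2|\mu|.$$
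An \emph{iterate} is a fixed iterate of $f_p$, restricted to a small set and read in this chart. Superscripts $x,y$ denote components. Let $\theta=-\log|\lambda|/\log|\mu|$. By Sternberg's theorem with parameters, near a parameter with irrational $\theta$ the chart can be taken of any prescribed finite smoothness, see \cite{IL}.

\subsection{Renormalization}

A \emph{tangency map} is a family $H$ from a neighborhood of a point $(c,0)$, $|c|<\frac12$, to a neighborhood of a point on the $y$-axis, with the following properties: $H^x(\cdot,0)$ has a non-degenerate critical point at $c$, $\partial_yH^x\ne0$ there, and the critical value $\varphi$ is one of the parameters. Denote the remaining parameters by $t$. We use two facts from \cite[Sections 3.4 and 6.3]{PT}.
\begin{itemize}
\item[(R1)] There are affine coordinates $(\xi,\eta)$, with $\xi=(x-c)/\tau$ and $|\tau|\asymp|\mu|^{-i}$, and a parameter $a$, proportional to $\mu^{2i}(\varphi-\varphi_i(t))$ with $\varphi_i\to0$, in which $f^i\circ H$ converges smoothly to $(\xi^2+a+\eta,0)$ as $i\to\infty$. The errors are exponentially small. A derivative in $t$ costs only a factor $i$, so the convergence includes the variable $t$. A further rescaling of $\eta$ gives the limit $(\xi^2+a,0)$.
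\item[(R2)] Given $T$, every diffeomorphism which is $C^2$ close enough to $(\xi^2-2,0)$ has a horseshoe whose local stable leaves cut each horizontal line in a Cantor set of thickness at least $T$. It contains the fixed point $\alpha$ with negative multiplier.
\end{itemize}
We add an elementary remark.
\begin{itemize}
\item[(R3)] Let $-3\le a\le1$. Suppose that, for $|y|\le|\tau|^3$ and $|x-c|=O(|\tau|^{1/2})$,
$$G^x=c+\tau a+\tau^{-1}(x-c)^2(1+o(1))+o(\tau),$$
with the corresponding estimate for $\partial_xG^x$, and that $|\partial_yG^x|\le|\tau|^{-3/2}$ and $\|G^y\|_{C^1}=o(\tau^3)$. Then on $\xi\ge3$ the map $G$ preserves almost horizontal curves and pushes them outward. The iterates of such a curve over $3\le\xi\le11$ therefore run along the $x$-axis to the boundary of the chart. They cross $W^s(P)$ transversally, provided that the half-axis of $c$ contains a transversal homoclinic point.
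\end{itemize}
If $|\lambda\mu^3|<1$, then (R3) applies to $f^i\circ H$, and the $x$-axis crosses the renormalization box.

\begin{lem}\label{red}
In the setting of Theorem A or B with $d=2$ there are, arbitrarily near the given parameter, an iterate of the family and a fixed saddle of it, again denoted by $f_p$ and $P$, such that:
\begin{itemize}
\item[-] $0<\lambda<1<\mu$ and $\lambda\mu^{10}<1$,
\item[-] both unstable branches of $P$ contain transversal homoclinic points,
\item[-] there is a curve of quadratic homoclinic tangencies of $P$, unfolding with non-zero speed, along which $d\theta\ne0$.
\end{itemize}
\end{lem}
\begin{proof}
We take the fixed point $\alpha$ of $f^i\circ H$ and the square of this map. Let $\mu_\alpha<-1$ be its multiplier and $J_\alpha$ its Jacobian. Then $\log|J_\alpha|=i\log|\lambda\mu|+O(1)$ in $C^1$, and
$$\theta_\alpha=1-\log|J_\alpha|/\log|\mu_\alpha|\to\infty.$$
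For $a$ near $-2$ or $-3$ the point $\alpha$ has transversal homoclinic points. It remains to find the curve.

Consider Theorem A. Near $-2$ there is a value $a_1$ at which the critical orbit of $\xi^2+a$ crosses $\alpha$ with non-zero speed. This gives a tangency curve which is $C^1$ close to $\{a=a_1\}$. Along it, the $t$-derivative of $\mu_\alpha$ is $o(1)$ and that of $\log|J_\alpha|$ has order $i$. Hence $d\theta_\alpha\neq0$.

Consider Theorem B. By \cite[Section 4]{BMP}, for large $i$ there is a curve of quadratic homoclinic tangencies of the original saddle, unfolding with non-zero speed, which crosses a strip of width of order $|\lambda|^{\vartheta i}$ around the graph of $\varphi_i$, with relative slope of order $i|\lambda|^{\vartheta i}$. Here $|\lambda|^\vartheta\mu^2>1$, so $dt/da$ is exponentially small along this curve. At $a=-3$ the derivative of $\mu_\alpha$ with respect to $a$ along the curve has order one and that of $\log|J_\alpha|$ is bounded. Hence $d\theta_\alpha\ne0$. By (R3), $\alpha$ is homoclinically related to the original saddle. The inclination lemma gives $C^1$ close curves of homoclinic tangencies of $\alpha$.
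\end{proof}

From now on $P$ is as in Lemma \ref{red}, and $p$ stays near a point of the tangency curve with irrational $\theta$. We fix an iterate $B$ which maps a transversal homoclinic point $(x_B,0)$, $|x_B|<\frac14$, to a point $(0,y_B)$.

\subsection{Thick horseshoes}

Let $k$ be a large integer and $Q=k^5$.

\begin{defin}
A horseshoe $\Lambda$ is \emph{$k$-thick} if it is homoclinically related to $P$ and the following holds. In a rectangle $\cR\subset\{|x|<\frac12\}$ around a segment of the $x$-axis there is a family of stable leaves $x=s(y,p)$ of $\Lambda$, with bounded $C^2$ norms, which cuts each horizontal line in a Cantor set of thickness at least $Q^4$.
\end{defin}

\begin{lem}\label{thick}
For every $k$, the curve of Lemma \ref{red} is accumulated by curves with the same properties along which there is a $k$-thick horseshoe.
\end{lem}
\begin{proof}
This is the argument of \cite[Section 6.4]{PT}. Apply (R1) and (R2). Along a curve which is $C^1$ close to $\{a=-2\}$, the manifold $W^u(\alpha)$ is tangent to the stable manifold of the other fixed point. By (R3), $W^s(P)$ accumulates on this stable manifold from the outside. Also $W^u(P)$ crosses $W^s(\alpha)$, so it accumulates on $W^u(\alpha)$. Just beyond the curve, $\alpha$ and $P$ are therefore homoclinically related, and there are $C^1$ close curves of homoclinic tangencies of $P$.
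\end{proof}

\begin{lem}\label{branch}
Let $\Lambda$ be $k$-thick over a compact set of parameters, and fix $r$. There is $C$ with the following property. For every parameter $p_1$, every leaf and every small $\varrho$ there is an iterate $W=(X,Y)$, defined for $|p-p_1|\le\varrho^{1/2}$ on a strip within $C\varrho$ of the leaf, such that:
\begin{itemize}
\item[-] $|\partial_xX|\ge(C\varrho)^{-1}$, and $\|D^jW\|\le C\varrho^{-j}$ in the variables $(x,y,p)$ for $j\le r+1$,
\item[-] for $|c|\le1/C$ the set $\{X=c\}$ is a graph $x=h(y,p,c)$ with $\|h\|_{C^2}\le C$. Its slope differs by at most $C(\varrho+d)$ from the slope of a leaf at any point at distance $d$.
\end{itemize}
\end{lem}
We call $W$ a \emph{return branch of width $\varrho$}.
\begin{proof}
Take a Markov cylinder of width $\asymp\varrho$ around the leaf, and prolong it by a bounded number of iterates to a transversal intersection with the $y$-axis. Its length $T$ is $O(|\log\varrho|)$. So the expansion $E_i$ after $i$ steps varies by a bounded factor over the strip and over the allowed parameters. For $j\geq2$, the chain rule and induction give $D^jW=O(\sum_i(E_T/E_i)E_i^j)=O(E_T^j)$. The second item follows from the graph transform and the fact that the stable directions of a surface horseshoe extend to a $C^1$ field \cite[Appendix 1]{PT}.
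\end{proof}

\subsection{Selection of parameters}

Let $u\mapsto p(u)$ be defined on a ball in $\R^D$, with $D=1$ or $2$, and let $z(u)\in\cR$. The numbers $s(z^y(u),p(u))-z^x(u)$, where $s$ runs over the leaves, form a Cantor set $C(u)$. We call $z$ a \emph{test} with linear form $\ell\ne0$ if the derivative of each of these numbers is within $Q^{-4}\|\ell\|$ of $-\ell$. The unbounded components of $\R\setminus C(u)$ also count as gaps.

The ball $B(u,R)$ is \emph{good} if, with $\rho=R\|\ell\|$, every gap of $C(u)$ which meets $[-2\rho,2\rho]$ has length at most $\rho/Q$. The point $u$ is \emph{very good below $\rho_0$} if for all $\rho\le\rho_0$ every gap of $C(u)$ which meets $[-4\rho,4\rho]$ has length at most $\rho/(2Q)$. In that case $z(u)$ lies on a leaf.

\begin{lem}\label{game}
Let $B(u,R)$ be good for a collection of at most $k^4$ tests.
\begin{itemize}
\item[(a)] It contains at least $(Q/10)^D$ disjoint balls of radius $R/Q$ which are good for all the tests.
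\item[(b)] Some point of $B(u,\frac23R)$ is very good for each test, below $R\|\ell\|/Q$.
\end{itemize}
\end{lem}
\begin{proof}
Fix a test. By thickness, all but at most one of the gaps which meet $[-2\rho,2\rho]$ have length at most $4\rho/Q^4$. For $|u'-u|\le R/2$, the set $C(u')$ equals $C(u)-\ell(u'-u)$ up to an error $\rho/(2Q^4)$. So, unless $\ell(u'-u)$ is within $10\rho/Q$ of the exceptional gap,
\begin{equation}\label{gaps}
\text{the gaps of $C(u')$ which meet $[-9\rho/Q,9\rho/Q]$ have length at most $5\rho/Q^4$.}
\end{equation}
The excluded slabs have total width at most $21k^4R/Q=21R/k$. Taking $u'$ in a lattice of mesh $3R/Q$ proves (a). Repeat this choice indefinitely, and let $\rho_j=\rho/Q^j$. At the limit point, \eqref{gaps} shows that for $j\ge1$ the gaps which meet $[-4\rho_j,4\rho_j]$ have length at most $7\rho_j/Q^3$. This proves (b).
\end{proof}

We will use the following consequence, which we call \emph{sliding}. Let $u$ be very good in a two-dimensional ball. Consider an arc of length $R'$, within the range of scales at which $u$ is very good, whose midpoint is at distance $o(R')$ from $u$. If the tests restrict to tests on the arc, with forms bounded away from zero, then the arc is good. By (b) it contains a point which is very good below a fixed multiple of $R'$.

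\subsection{Folds}

The integer $r$ will be fixed in Section 5.

\begin{defin}
A family of maps $\Psi(\xi,\eta;u)\in\R^2$, defined for $|\xi|,|\eta|\le2$ and $|u|\le1$, is a \emph{$\beta$-fold of amplitude $A$} if
$$\left\|A^{-1}D_{\xi,\eta}\Psi-\begin{pmatrix}2\xi&1\\0&0\end{pmatrix}\right\|_{C^{r-1}}\le\beta .$$
The norm includes the variable $u$. The \emph{tip} of the fold is $\Psi(0,0;u)$.
\end{defin}

\begin{lem}\label{chain}
Let $\Psi_1,\dots,\Psi_K$ be $\beta$-folds of amplitudes $A_j$, with $\|\Psi_j-(1,0)\|_{C^r}\le\beta$ for $j<K$. Then $\Psi_K\circ\dots\circ\Psi_1$ is an $O(\beta)$-fold of amplitude $2^{K-1}A_1\cdots A_K$, and its $C^r$ norm is $O(\|\Psi_K\|_{C^r})$. The constants depend only on $K$ and $r$.
\end{lem}
\begin{proof}
Each intermediate position is $(1,0)+O(\beta)$ in $C^r$. So the derivative of the composition, divided by $A_1\cdots A_K$, is
$\left(\begin{smallmatrix}2&1\\0&0\end{smallmatrix}\right)^{K-1}\left(\begin{smallmatrix}2\xi&1\\0&0\end{smallmatrix}\right)+O(\beta)$ in $C^{r-1}$.
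\end{proof}

\section{Interpolation by quadratic words}

A \emph{word} of length $L$ is a composition of $L$ real polynomials of degree two. Affine maps are absorbed into the adjacent factors. Let $\cA=\{1,\dots,k\}$. A function on $\cA^j$ has \emph{rank} at most $\nu$ if it is a sum of $\nu$ products $f_1(w_1)\cdots f_j(w_j)$. For $v:\cA^5\to\R$ we write $v_j(w)=v(w_1,\dots,w_j,1,\dots,1)$.

In this section and the next, $N\to\infty$. The constants in $O(\cdot)$ may depend on $k$, but \emph{the named constants do not}.

\begin{prop}\label{dec}
Given $c_0,C_0>0$ there is $C'$, and given also $\nu,E,r$ there is $C_2$, with the following property. Let $a_1=0,a_2,\dots,a_k$ be distinct numbers and let $N$ be large. Let $v,g:\cA^5\to\R$ have rank at most $\nu$, with $|g|\le1$ and
\begin{equation}\label{leg}
v-v_{j-1}=\kappa_j\bigl(a_{w_j}+O(e^{-c_0N})\bigr),\qquad e^{-C_0N}\le|\kappa_j|\le1,\qquad j=1,\dots,5,
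\end{equation}
where the $\kappa_j$ do not depend on $w$. Then there is a word $\mathcal D$ of length at most $C_2k$ such that:
\begin{itemize}
\item[(i)] $|\mathcal D(v(w))-g(w)|\le e^{-EN}$ for all $w$,
\item[(ii)] within $e^{-C'N}$ of $v(w)$ we have $|\mathcal D'|\ge1$ and $|\mathcal D^{(j)}|\le e^{jC'N}$ for $1\le j\le r+1$,
\item[(iii)] $\mathcal D$ consists of at most $C_2$ blocks. A block is either an affine map whose coefficients and inverse slope are at most $e^{C_2N}$, or a word whose factors lie in a compact set independent of $N$.
\end{itemize}
\end{prop}

We first show that short words can imitate certain piecewise affine maps. Then we solve the interpolation problem with such maps. For $R\ge2$ and $t\in\R^{R-1}$, let $\Pi_t$ be the composition of the maps $x+t_ix^2$.

\begin{lem}\label{jets}
There is $t^0$, with non-zero entries, near which the $R$-jet of $\Pi_t$ at $0$ is a local diffeomorphism into the group of $R$-jets of the form $x+O(x^2)$.
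\end{lem}
\begin{proof}
Let $V_j$ be the Zariski closure of the set of jets of compositions of $j$ maps $x+tx^2$. These varieties are irreducible and nested. If $V_j=V_{j+1}$, then $V_j$ is a closed semigroup, hence a group. Its Lie algebra contains $x^2\partial_x$. It also contains $x^3\partial_x$, because $(x+tx^2)\circ(x-tx^2)=x-2t^2x^3+t^3x^4$. These two fields generate all $x^i\partial_x$, $i\ge2$. So $\dim V_j$ increases strictly until it equals $R-1$. The map in the statement is therefore dominant, and it has full rank at a generic real point.
\end{proof}

\begin{lem}\label{merge}
Let $a_1,\dots,a_k$ be distinct, and let $\psi_i^0$ be local diffeomorphisms with $\psi_i^0(a_i)=0$. There is a word $S^0$ of length at most $(2R+2)k$, non-critical at the $a_i$, with the following property. If $\rho$ is small and $\psi_i=\psi_i^0+O(\rho)$ in $C^{R+1}$, then there is a word $S$, whose factors are $O(\rho)$ close to those of $S^0$, such that $\phi=S\circ\psi_1^{-1}$ satisfies
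$$S(x)=\phi(\psi_i(x))+O(\rho^{R+1})\qquad\text{for }x=a_i+O(\rho).$$
\end{lem}
\begin{proof}
Let $a<b$ be the two smallest points, and let $g$ be a local diffeomorphism from $a$ to $b$. It suffices to find a word $S$ of length $2R+2$ with three properties:
\begin{itemize}
\item[-] it is non-critical at all the points,
\item[-] it identifies $a$ with $b$, and no other pair,
\item[-] the $R$-jet at $a$ of $(S|_b)^{-1}\circ S|_a$ equals that of $g$, and depends submersively on the factors.
\end{itemize}
Indeed, the implicit function theorem then realizes every nearby jet, and we merge the points two at a time.

Choose the critical point of the first factor close to $(a+b)/2$ but different from it. After an affine change we have $a=0$ and $b=1$. The other points are distinct and lie as far away as we like on one side, while $g'(0)$ stays in a compact subset of $\R\setminus\{0\}$. Put $m=2^{R-1}$, $s=mg'(0)$, and
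$$U(x)=\frac{\Pi_t(x/\delta)}{\Pi_t(1/\delta)},\qquad V(x)=\frac{\Pi_{t^0}((x-1)/(s\delta))}{\Pi_{t^0}(-1/(s\delta))}.$$
As $\delta\to0$, $V\circ U$ tends to $(1-x^m)^m$. Moreover, with non-zero $c=c(t)$ and $c'$,
\begin{align*}
V\circ U(\delta h)&=1+\delta^m\bigl(c\,\Pi_t(h)+o(1)\bigr),\\
V\circ U(1+\delta g'(0)h')&=\delta^m\bigl(c'\,\Pi_{t^0}(h')+o(1)\bigr),
\end{align*}
together with all derivatives in $h,h',t$.

A quadratic factor which keeps two points distinct can multiply the ratio of the slopes at these points by any number other than $0$ and $\pm1$. So two factors can multiply it by any non-zero number. A last factor folds the two points together, and we allow its critical point to move by $O(\delta^m)$. In the limit, the condition that $h$ and $h'$ have the same image becomes
$$\Pi_{t^0}(h')=v+\varkappa\,\Pi_t(h),$$
where $(v,\varkappa,t)$ is free near $(0,1,t^0)$. The map $g$ becomes $h'=h$. By Lemma \ref{jets} this is a non-degenerate solution, so it persists for small $\delta>0$. The limit word ranges over a compact set of polynomials of fixed degree. Hence it is monotone on the half-line which contains the distant points, and it keeps them distant.
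\end{proof}

Let $\rho$ be small. A \emph{move} of ratio $\rho_*$, where $\rho^6\le|\rho_*|\le\rho$, acts on points $x=a_i+O(\rho_*)$ by
$$x\mapsto\rho_*^{-1}\psi_i(x),\qquad \psi_i(x)=(1+\alpha_i)(x-a_i)+\beta_i,\qquad \alpha_i=O(\rho),\quad\beta_i=O(\rho_*).$$
Moves are applied to a function of $w$, which we call the \emph{register}. For $j\le5$ let $e_j(w)=\sum_{i\le j}\rho^{i-1}a_{w_i}$.

\begin{lem}\label{add}
For every $\nu$ there is $T$, independent of $k$, with the following property. Let $g$ be a function of $(w_1,\dots,w_j)$ of rank at most $\nu$, and let $|g|,|\pi|\le\rho^{2T}$. Then $T$ moves of ratio $\rho$ transform the register $e_j+\pi$ into $e_j+\rho^{-T}(\pi+g)$.
\end{lem}
\begin{proof}
The \emph{plain} move has $\alpha_i=0$ and $\beta_i=\rho^ja_i$. It permutes the $j$ letters cyclically and divides the remainder $\pi$ by $\rho$. We record the remainder multiplied by $\rho$ to the number of moves made so far, so that plain moves do not change it. When $w_i$ is the leading letter, a change of $\beta$ translates the remainder by any small function of $w_i$.

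We can also multiply the remainder by $1+\gamma(w_i)$, for any $\gamma=O(\rho)$. Write the register as $a_{w_i}+\rho e'+\pi$, where $e'$ encodes the other letters. Use the slope $1+\alpha(w_i)$ now, and the slope $1+\alpha'(w_i)$ exactly $j$ moves later. Just before the last division by $\rho$, the actual remainder is
$$\rho^{-j}(1+\alpha)(1+\alpha')\pi+\rho e'\bigl(\rho^{-j}\alpha(1+\alpha')+\alpha'\bigr).$$
Take $\alpha'=\gamma/(1-\rho^j)$ and $\alpha=-\rho^j\alpha'/(1+\alpha')$. Then the second term vanishes and $(1+\alpha)(1+\alpha')=1+\gamma$. Between these two moves the term which involves $e'$ is $O(\rho^2)$, so all moves are admissible.

The commutator of the translation by $f$ and the multiplication by $1+\gamma$ is the translation by $\gamma f$. Start with the translation by $\rho^{1-j}f_1(w_1)$ and take successive commutators with the multiplications by $1+\rho f_i(w_i)$, where $|f_i|\le1$ and $2\le i\le j$. This gives the translation by $f_1\cdots f_j$, in a number of moves bounded by an absolute constant.

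Finally, $g$ lies in a tensor product of $j$ spaces of dimension at most $\nu$. In orthonormal bases it is a sum of $\nu^j$ products, each of size $O(\sup|g|)$. Add them one after the other, and complete with plain moves up to a fixed multiple $T$ of $60$. All remainders stay $O(\rho^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dec}]
Let $\tilde g$ be obtained from $\Pi_{t^0}^{-1}(e^{-c_0N}g)$ by truncating the Taylor series of $\Pi_{t^0}^{-1}$ at order $\lceil E/c_0\rceil+2$. Its rank is bounded independently of $k$ and $R$. Choose $T$ from Lemma \ref{add} for this rank plus $2\nu+1$, and let $\rho^{4T}=e^{-c_0N}$.

\emph{The piecewise affine solution.} Let $x_j=(v-v_{j-1})/\kappa_j$ and $g_j=(v_j-v_{j-1})/\kappa_j$. Then $g_j$ depends only on $w_1,\dots,w_j$ and has rank at most $2\nu$. Both $x_j$ and $g_j$ equal $a_{w_j}+O(\rho^{4T})$. Moreover
$$x_j-g_j=(\kappa_{j+1}/\kappa_j)\,x_{j+1}\quad(j<5),\qquad x_5=g_5 .$$
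We claim that for each $j$ the register can be brought to the form $e_j+\omega_j(x_j-a_{w_j})$, with $\omega_1=1$ and $\omega_j=\rho^{-1}$ for $j>1$. For $j=1$ this is the affine function $x_1$ of $v$.

Assume the claim for some $j<5$. Use Lemma \ref{add} to subtract $\omega_j(g_j-a_{w_j})$. This leaves $e_j+\kappa x_{j+1}$, with a constant $\kappa$ such that $e^{-C_0N}\le|\kappa|\le\rho^j$. After at most $4TC_0/c_0$ rounds of $j$ plain moves we have $\rho^{2j}\le|\kappa|\le\rho^j$. The register now displays $j+1$ letters, the last one at the scale $\kappa$. Make $j+1$ moves, each of which removes the leading letter, reinserts it at $\rho$ times the scale of the last letter, and rescales so that the next letter is leading. The product of the ratios is $\kappa\rho$, which gives the claim for $j+1$.

For $j=5$, use Lemma \ref{add} to replace the remainder by $\rho^5\tilde g$. Then make five moves with $\alpha_i=\beta_i=0$. The register is now $\tilde g$. The total number $T'$ of moves is bounded independently of $k$ and $N$. The total slope with respect to $v$ lies between $1$ and $e^{(C_0+c_0)N}$.

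\emph{Replacing moves by words.} Suppose that the word constructed so far equals $\chi(\text{register})$ up to an error $\epsilon$, where $\chi=\mathrm{id}+O(\rho)$ in $C^{R+1}$ on bounded sets. Apply Lemma \ref{merge} to the maps $\psi_i\circ\chi^{-1}$ of the next move, with $\psi_i^0=x-a_i$, and compose the word with $(S-\phi(0))/(\rho_*\phi'(0))$. The result equals $\tilde\chi(\text{new register})$, where
$$\tilde\chi(x)=\frac{\phi(\rho_*x)-\phi(0)}{\rho_*\phi'(0)}=x+O(\rho),$$
up to an error $O(\rho^{-6}(\epsilon+\rho^{R+1}))$. After the last move the error is $O(\rho^{R+1-6T'})$. By Lemma \ref{jets} there is $t$ such that $\Pi_t\circ\chi$ and $\Pi_{t^0}$ have the same $R$-jet. We finish by composing with $e^{c_0N}\Pi_t$.

A sufficiently large $R$, independent of $k$, gives (i), the bound on the length, and (iii). Each step is a bounded polynomial followed by a dilation, and its slope is $1+o(1)$ times the slope of the move. This gives (ii) with $C'=C_0+3c_0$.
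\end{proof}

\section{Critical points with many pasts}

For $w\in\cA^5$ let $n_{2j-1}=N+w_j$ and $n_{2j}=N-w_j$, and consider the iterate
$$A_w=f^{n_1}\circ B\circ f^{n_2}\circ B\circ\dots\circ f^{n_{10}}\circ B ,$$
in which the maps $f^{n_i}$ are linear passages through the chart. Let $H$ be a real function on the $e^{-n}$-ball around a point $(c,0)$, $|c|<\frac12$, such that
\begin{equation}\label{H}
\|H\|_{C^r}\le e^{(r+1)n},\qquad H=H_x=0,\quad H_{xx}=2,\quad |H_y|\ge e^{-3n}\ \text{ at }(c,0).
\end{equation}

\begin{lem}\label{addr}
There are $c_0,C_0>0$, depending only on $\lambda$ and $\mu$, with the following property. For every $E$ and every sufficiently large $r$ there are integers $\nu$ and $C_*\ge10r$ such that, for $N=C_*n$ and large $n$, the function $H\circ A_w(\cdot,0)$ has a critical point $c(w)$ near $x_B$, with critical value $v(w)$, and:
\begin{itemize}
\item[(i)] $c(w)$ and $v(w)$ are within $e^{-EN}$ of functions of rank at most $\nu$,
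\item[(ii)] $v$ satisfies \eqref{leg} with $a_i=\lambda^i-\lambda$,
\item[(iii)] $\|D^j(H\circ A_w)\|\le e^{jC_0N}$ for $1\le j\le r$ on the $e^{-C_0N}$-ball around $(c(w),0)$. At its center, the derivatives $\partial_{xx}$ and $\partial_y$ of $H\circ A_w$ have modulus at least $e^{-C_0N}$.
\end{itemize}
\end{lem}
\begin{proof}
Write $B$ in cross form: $x_{\rm in}=g(x_{\rm out},y_{\rm in})$ and $y_{\rm out}=h(x_{\rm out},y_{\rm in})$, where $h(0,0)=y_B\ne0$ and $h_y\ne0$. Let $(x_i,y_i)$ be the point after the passage $f^{n_i}$, and let $(x_{11},y_{11})$ be the initial point, with $y_{11}=0$. Then
\begin{equation}\label{cross}
x_{i+1}=g(\mu^{-n_i}x_i,y_{i+1}),\qquad y_i=\lambda^{n_i}h(\mu^{-n_i}x_i,y_{i+1}).
\end{equation}
By the implicit function theorem, all the coordinates are fixed smooth functions of $x_1$ and of the twenty numbers $\mu^{-n_i},\lambda^{n_i}$. These numbers are $O(\mu^{-N})$. Write $y_1=Y_w(x_1)$. The critical point of $H(x_1,Y_w(x_1))$, and hence $c(w)$ and $v(w)$, are functions of the twenty numbers, with $C^{r-1}$ norm at most $e^{C(r)n}$. Every monomial in these numbers is a product of functions of single letters. Taylor's formula therefore gives (i).

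For (ii), compare $w$ with $w'=(w_1,\dots,w_{j-1},1,\dots,1)$. After the passage $f^{n_{2j-1}}$ the two images of the $x$-axis are graphs with slope $O(\lambda^N)$. Their heights differ by $\lambda^Ny_B(\lambda^{w_j}-\lambda+O(\mu^{-N}))$. The remaining $2j-2$ passages are the same for $w$ and $w'$. Interpolate linearly between the two graphs, and differentiate \eqref{cross} with $x_1$ fixed. Induction on $i$ gives
$$\delta x_i=O(\delta y_i),\qquad \delta y_i=\lambda^{n_i}\bigl(h_y(0,0)+O(\mu^{-N})\bigr)\delta y_{i+1}.$$
Since $n_1+\dots+n_{2j-2}=(2j-2)N$, we get, uniformly in $x_1$,
$$Y_w-Y_{w'}=\lambda^{(2j-1)N}h_y(0,0)^{2j-2}y_B\bigl(\lambda^{w_j}-\lambda+O(\mu^{-N})\bigr).$$
The difference of the minima of two functions lies between their differences at the two minimum points. These points are within $e^{C(r)n}\lambda^N$ of $(c,0)$. So $v(w)-v(w')$ is $H_y(c,0)$ times the last expression, with the error term multiplied by $e^{C(r)n}$. For large $C_*$ this gives (ii), with $c_0=\frac12\log\mu$.

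We have $\|D^jA_w\|=O(\mu^{10jN})$ and $|dx_1/dx_{11}|\ge1$. This gives the upper bounds in (iii) and the lower bound for $\partial_{xx}$. At the critical point the gradient of $H\circ A_w$ is vertical, and its norm is at least $|H_y|/\|DA_w^{-1}\|\ge e^{-4n}\lambda^{10N}$.
\end{proof}

\section{Reproduction of flat folds}

We choose the constants in the following order. None of them depends on $k$ or on $\Lambda$.
\begin{itemize}
\item[-] The constants $c_0,C_0,C'$ are those of Lemma \ref{addr} and Proposition \ref{dec}. The integer $C_1$ is much larger than $C_0$ and $C'$, and $E=50C_1$.
\item[-] The integers $r\ge20$, $\nu$ and $C_*$ are given by Lemma \ref{addr}. The integer $C_2$ is given by Proposition \ref{dec} for the rank $3\nu+6$.
\item[-] The constant $C_3$ is much larger than all of these, and $k_0$ is much larger than $C_3$.
\end{itemize}
For $k\ge k_0$ and a large integer $n$, put $L=C_2k+2$ and
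$$N=C_*n,\qquad\Delta=e^{C_1N},\qquad\sigma=\Delta^{-10},\qquad\tau=e^{-C_3N}.$$
Put also $F_i=3(i+1)kN$ for $0\le i<L$, and $F_L=F_{L-1}$. We write $a\lesssim b$ if $|a|\le e^{CN}|b|$ for large $n$, where $C$ is independent of $k$ and of $C_3$. We write $a\approx b$ if this holds in both directions.

\begin{defin}\label{sys}
Let $\Lambda$ be $k$-thick. A \emph{$(k,\Lambda)$-system} of order $n$, error $\beta$ and transversality $M$ consists of the following.
\begin{itemize}
\item[-] An embedding $u\mapsto p(u)$ of the disc $|u|\le e^{-n}$, with $\|Dp\|_{C^{r-1}}\le\beta$, whose Jacobian varies by a factor at most $e^n$.
\item[-] Iterates $\Phi_0,\dots,\Phi_L$ with values in $\cR$. Each $\Phi_i$ is defined on a box centered on the segment $|x|<\frac13$ of the $x$-axis. The box has coordinates $(\xi,\eta)$, obtained by rescaling the two axes by factors of modulus in $[e^{-n},1]$. In the variables $(\xi,\eta;e^nu)$, the map $\Phi_i$ is a $\beta$-fold of $C^r$ norm at most $e^n$, whose amplitude has modulus in $[e^{-F_i-n},e^{-F_i+n}]$.
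\item[-] Linear forms $\ell_i$, with norms in $[1/M,M]$ and mutual angles at least $1/M$, such that the $u$-derivative of the tip of $\Phi_i$ is within $\beta$ of $(\ell_i,0)$.
\end{itemize}
For small $\beta$ the tips are tests. We require that the disc is good for them.
\end{defin}

\begin{prop}\label{main}
There is $C_4$, independent of $k$, with the following property. Let $k\ge k_0$ and $k'\in\{k,k+1\}$. Let $\Lambda$ be $k$-thick and $\Lambda'$ be $k'$-thick over a compact set of parameters. Fix $M$ and $a\in[-3,0]$. If $n$ is large and $\beta$ is small, then the disc of any $(k,\Lambda)$-system over this set is the root of a finite tree of nested compact sets, such that:
\begin{itemize}
\item[(1)] Each step is free or forced. A \emph{free} step replaces a disc by at least $Q^2/100$ disjoint discs which are $Q$ times smaller. A \emph{forced} step replaces a disc by one subset, of relative area at least $e^{-C_4N}$. Each forced step comes directly after at least $kN/\log Q$ free steps.
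\item[(2)] Each terminal set results from a forced step, and is the parameter domain of a $(k',\Lambda')$-system. This system has order $30C_1N$, error $o(1)$ as $n\to\infty$, and transversality depending only on $k'$. Its coordinate $u'$ satisfies $\|du/du'\|\le Q^{-m}$, where $m$ is the number of free steps on the branch.
\item[(3)] On each terminal set there is an iterate $G_0$, ending with at least $n$ steps inside the chart, which after rescaling a box on the $x$-axis is $(\xi^2+a,0)+o(1)$ in $C^2$. It satisfies the assumptions of (R3).
\end{itemize}
\end{prop}

\begin{proof}
Let $\varrho_i=\tau^{-10}e^{-F_i}$. We attach return branches of width $\varrho_i$ to the folds $\Phi_i$, in increasing order of $i$, treating the last two folds together. Before each attachment we apply Lemma \ref{game}(a) to the folds not yet used, until the radius lies in $[e^{2N}\varrho_i,Qe^{2N}\varrho_i)$. These are the free steps. Each attachment is a forced step.

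\medskip
\emph{Step 1: the polynomial.} After the first series of free steps the disc has radius less than $e^{-2kN}\le\tau^{100}$. Let $u_0$ be its center, and let $s_i$ be the slope of the leaf nearest to the tip of $\Phi_i$. At $u_0$, the function $\Phi_i^x-s_i\Phi_i^y$ has a critical point $c_i$ on the $x$-axis. An affine normalization of its values turns it into a function $H_i$ which satisfies \eqref{H}.

Apply Lemma \ref{addr} to $H_1$, at the parameter $p(u_0)$, to get $c(w)$ and $v(w)$. Let $L'=C_2k'+2<k^2$. Let $h$ be $1/(10k^2)$ times the diameter of the Cantor set which $\Lambda'$ cuts on the $x$-axis. Apply Lemma \ref{game}(b) to the tests $e\mapsto(e+lh,0)$, $0\le l\le L'$, near the middle of this set. We get a number $e$ such that all the points $e+lh$ are very good for $\Lambda'$, below a scale independent of $n$.

Let $w^+$ be obtained from $w$ by replacing $(w_3,w_4,w_5)$ with its lexicographic successor, and let $l(w)=k(w_1-1)+w_2-1$. Define
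$$g(w)=\begin{cases}c(w^+)+\sigma&\text{if }(w_3,w_4,w_5)\ne(k,k,k),\\ e+l(w)h&\text{otherwise.}\end{cases}$$
The successor map has three cases, and in each of them it acts letter by letter. So $g$ is within $e^{-EN}$ of a function of rank at most $3\nu+6$. Apply Proposition \ref{dec} to the low rank approximations of $v$ and $g$. By the choice of $C_1$ and $E$, the functions $\psi_w=\mathcal D\circ H_1\circ A_w$ satisfy, at $(c(w),0)$,
\begin{equation}\label{model}
|\psi_w-g(w)|\le\sigma^4,\qquad\partial_x\psi_w=0,\qquad|\partial_{xx}\psi_w|\ge\Delta^{-1},\qquad|\partial_y\psi_w|\ge\Delta^{-1}.
\end{equation}
Ignoring surplus folds, we may write $\mathcal D=q_{L-1}\circ\dots\circ q_2$, with $q_i(\xi)=\alpha_i(\xi-\gamma_i)^2+\delta_i$. By Proposition \ref{dec}(iii), the numbers $\alpha_i^{\pm1},\gamma_i,\delta_i$ and all intermediate values are $\lesssim1$. Working block by block, we also see that $C^r$ errors $\lesssim\tau$ in the factors produce a $C^r$ error $\lesssim\tau$ in the composition.

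\medskip
\emph{Step 2: attaching a return branch.} Let $i\le L-2$ and $\varrho=\varrho_i$. By Lemma \ref{game}(b) the current disc contains a very good point. There the tip of $\Phi_i$ lies on a leaf. Let $W_i=(X,Y)$ be a return branch of width $\varrho$ for this leaf. The parameters for which the tip lies on $\{X=0\}$ form a curve, almost parallel to $\ker\ell_i$, which passes within $O(\varrho)$ of the very good point. Slide onto an arc of length $e^N\varrho$ of this curve. This gives a point $u_*$ on the curve which is very good for all later folds, below $\varrho$.

Write $u=u_*+\tau^9\varrho\,\hat u$, with $|\hat u|\le1$. In the variables $(\xi,\eta,\hat u)$, the map $\Phi_i$ is constant up to $O(\tau^9\varrho)$ in $C^r$. By Lemma \ref{branch}, $DX\circ\Phi_i$ equals $(1,-s_i)+O(\tau^9)$ in $C^{r-1}$, times a constant of order $1/\varrho$. Therefore
\begin{equation}\label{E}
X\circ\Phi_i(z;u)=X\circ\Phi_i(c_i,0;u)+\kappa_i^0\,\tilde H_i(z;\hat u),
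\end{equation}
where $\kappa_i^0\approx\tau^{10}$ is constant and, in the variables $(x,y,\hat u)$,
\begin{equation}\label{Htilde}
\|\tilde H_i-H_i\|_{C^{r-1}}\le\tau^8,\qquad\|\tilde H_i\|_{C^r}\le e^N.
\end{equation}
The first term on the right of \eqref{E} is $\lesssim\tau^{10}$ at $u_*$. Its $u$-derivative is close to $\ell_i$ times a constant of order $1/\varrho$.

Let $G_i=f^{j}\circ W_i\circ\Phi_i$ and $\kappa_i=\mu^j\kappa_i^0$. The variation of $\mu^j$ over the disc is negligible. By the choice of $j$ we can prescribe $|\kappa_i|$ up to a factor $\mu$. We will always have $\tau^{-8}\le\mu^j\le\tau^{-12}$. Since $\lambda\mu^{10}<1$,
\begin{equation}\label{G}
G_i^x=X_i(u)+\kappa_i\tilde H_i,\qquad\|G_i^y\|_{C^r}\le\tau^{70},\qquad X_i(u)=\mu^j\,X\circ\Phi_i(c_i,0;u).
\end{equation}
Once $\kappa_i$ is known, choose any target $x_i^*\in[-1,1]$. The curve $\{X_i=x_i^*\}$ passes at distance $\lesssim\tau^{10}\varrho$ from $u_*$. Slide onto an arc of length $\tau^9\varrho$ of this curve, and take the disc of radius $\tau^{30}\varrho$ around the resulting point. This is the forced step. The new disc is good for the later folds, and on it $X_i=x_i^*+O(\tau^{17})$.

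\medskip
\emph{Step 3: the choice of slopes and targets.} In all boxes put $y=\tau^{10}\eta$.

For $i=0$ take $|\kappa_0|\asymp1/\tau$, $\tau_0=1/\kappa_0$ and $x_0^*=c_0+\tau_0a$. (Here $c_0$ is the critical point of $H_0$.) In the coordinate $x=c_0+\tau_0\xi$, \eqref{Htilde} and \eqref{G} give (3).

For $i=1$ take $|\kappa_1|\asymp\tau$, $\tau_2=\kappa_1$ and $x_1^*=c_2-\tau_2\gamma_2$. For $2\le i<L$ use the coordinate $x=c_i+\tau_i(\xi-\gamma_i)$ in the box of $\Phi_i$, and choose $\kappa_i$ so that
$$\tau_{i+1}:=\kappa_i\tau_i^2/\alpha_i$$
has modulus in $[\tau,\mu\tau]$. For $2\le i\le L-2$ take $x_i^*=c_{i+1}+\tau_{i+1}(\delta_i-\gamma_{i+1})$.

In these coordinates $G_1$ is $(\tilde H_1,0)$ and $G_i$ is $(q_i(\xi),0)$, up to errors $\lesssim\tau$ in $C^r$. To see this, use Taylor's formula for $H_i$ and the first bound in \eqref{Htilde}. For derivatives of order $r$ the second bound is enough, because every variable has been contracted by a factor $\lesssim\tau$.

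\medskip
\emph{Step 4: the last two folds.} At a very good point, choose return branches of the same width $\varrho=\varrho_L$ for $\Phi_{L-1}$ and $\Phi_L$. The two curves on which the tips lie on $\{X=0\}$ are transversal. They meet at a point $u_*$ at distance $O(\varrho)$, and around it \eqref{E}--\eqref{G} hold for both folds. Moreover $(X_{L-1},X_L)$ is a coordinate system there.

Take $\kappa_{L-1}$ as in Step 3, take $|\kappa_L|\asymp\tau^{-3/2}$, and put $\omega=1/(2\kappa_L\tau_L)$. Then $|\omega|\asymp\tau^{1/2}$. Define the new parameter $u'=(u_1',u_2')$, $|u'|\le\sigma^3$, by $b=1+u_1'/h$ and
$$X_{L-1}=c_L+\omega b+\tau_L(\delta_{L-1}-e),\qquad X_L=e+u_2'-\kappa_LH_L(c_L+\omega b,0).$$
After division by the respective factors $\mu^j$, both right hand sides are $\lesssim\tau^{11}$ in $C^r$. So $u'\mapsto u$ is a well defined embedding, with $\hat u\lesssim\tau$ and with derivatives $\lesssim\tau^{11}\varrho$. The equations are triangular, so its Jacobian is $\approx\tau^{23}\varrho^2$ and is constant up to a bounded factor. Its image is the terminal set. This proves (1) and the bound on $du/du'$, and it gives the conditions on the embedding in Definition \ref{sys}.

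If $\xi$ denotes the value of $q_{L-1}$, then the point enters the last fold at $x=c_L+\omega b+\tau_L(\xi-e)$. By Taylor's formula it leaves $G_L$ at
$$x=e+u_2'+b(\xi-e),$$
up to an error $\lesssim\tau^{1/2}$ in $C^r$. For the relevant $\xi$ this value lies in $[-1,1]$, so the last linear passage stays in the chart, although $X_L$ is large.

\medskip
\emph{Step 5: the new folds.} Let $\Psi_w=G_L\circ\dots\circ G_1\circ A_w$. On the $\Delta^{-1}$-ball around $(c(w),0)$, and in the variables $(x,y,u')$, the previous steps give
\begin{equation}\label{link}
\bigl\|\Psi_w^x-e-u_2'-b(\psi_w-e)\bigr\|_{C^2}\lesssim\tau^{1/2},\qquad\|\Psi_w^y\|_{C^r}\le\tau,\qquad\|D^j\Psi_w\|\le\Delta^j
\end{equation}
for $1\le j\le r$. Consider the box
$$x=c(w)+\sigma\xi,\qquad y=\frac{\sigma^2\partial_{xx}\psi_w}{2\,\partial_y\psi_w}\,\eta ,$$
where the derivatives are taken at its center. The vertical scale lies between $\sigma^2\Delta^{-4}$ and $\sigma^2\Delta^3$. Rescale $u'$ by $\sigma^3$. By \eqref{model}, \eqref{link} and Taylor's formula, $\Psi_w$ is an $O(\sigma\Delta^7)$-fold of amplitude $\frac12\sigma^2\partial_{xx}\psi_w$. If $w^+$ is defined, read the values of $\Psi_w$ in the box of $w^+$. Then it is $(1,0)+o(1)$ in $C^r$, and it is an $o(1)$-fold whose amplitude has modulus in $[\sigma^2,\sigma^{1/2}]$.

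For each $l\le L'$, the $k^3$ maps $\Psi_w$ with $l(w)=l$ thus form a chain as in Lemma \ref{chain}. Put $n'=30C_1N$, so that $e^{-n'}=\sigma^3$. The exponents $F'_l$ required for the order $n'$ are at most $Ck^2N$, with $C$ independent of $k$. The amplitude of the whole chain is less than $e^{-k^3N}$. So a suitable final segment of the chain has amplitude within a factor $e^{n'}$ of $e^{-F_l'}$. This segment is the new fold $\Phi_l'$.

On their boxes, the maps $\Psi_w$ have $x$-derivative $o(1)$, bounded $u'$-derivative and negligible $y$-component. By \eqref{link}, the tip of $\Phi'_l$ therefore has derivative $(\ell'_l,0)+o(1)$, with $\ell_l'(u')=lu_1'+u_2'$.

It remains to make the disc good. At $u'=0$ the tip of $\Phi_l'$ is the image under the last map $\Psi_w$ of a point $\xi=1+o(1)$ of its box. It differs from the critical value of $\Psi_w$ by about $\sigma^2\partial_{xx}\psi_w/2$, which is larger than $\sigma^3$. To absorb this shift, note that Steps 4 and 5 hold equally on the larger disc $|u'|\le\sigma\Delta^{-5}$. Indeed, on that disc the tips move by $o(\sigma)$. By \eqref{link}, the parameter changes $D_{x,y}\Psi_w$ by the factor $b=1+o(1)$ and a negligible term, and the derivatives of order at least three contribute $o(1)$ to the error of each fold. The shift is at most $\sigma^2\Delta^2=o(\sigma\Delta^{-5})$. The points $e+lh$ are very good at $p(u_0)$, and $|p-p(u_0)|\le\tau^{100}$. Hence the larger disc is good for the new tips. By Lemma \ref{game}(b) it contains a good disc of radius $\sigma^3$. We translate $u'$ so that this is the disc $|u'|\le\sigma^3$. All estimates remain valid, and (2) is proved.
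\end{proof}

\section{Existence of flat folds}

The first system requires many critical passages, and the family has only two parameters. We obtain additional, virtual, parameters from saddle-nodes. Each stage loses finitely many derivatives. Since the chart can be as smooth as we like, we use ``smooth'' to mean ``of sufficiently high finite class''.

\subsection{A tower of saddle-nodes}

The next lemma is classical, see \cite{DRV,IL}. We include a proof to cover the extra parameters $q$.

\begin{lem}\label{fatou}
Let $g(x)=x+(x^2+\eps)U(x,\eps,q)$, with $U>0$ smooth. There are functions $\Phi^-$ on $x<0$ and $\Phi^+$ on $x>0$, with $\partial_x\Phi^\pm>0$, and functions $b>0$ and $b'$ of $(\eps,q)$, all smooth up to $\eps=0$, such that
$$\Phi^+(g^m(x))=\Phi^-(x)+m-T,\qquad T=\eps^{-1/2}b+b',$$
for orbits which pass from $x<-\sqrt\eps$ to $x>\sqrt\eps$. Outside $|x|\le 2\sqrt\eps$ we have $\Phi^\pm\circ g=\Phi^\pm+1$. During the passage, the derivatives of the iterates are bounded by powers of $1/\eps$.
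\end{lem}
\begin{proof}
For a polynomial $V$ in $(x,\eps)$, the substitution $y=x+s(x^2+\eps)U$ gives
$$\int_x^{g(x)}\frac{V(y)\,dy}{y^2+\eps}=U\int_0^1\frac{V(x+s(x^2+\eps)U)\,ds}{1+2sxU+s^2(x^2+\eps)U^2}.$$
Give $x$ weight $1$ and $\eps$ weight $2$. This operator multiplies each monomial by $U(0,0,q)$, up to terms of higher weight. So for any $R$ we can choose $V$, smooth in $q$, such that the integral equals $1+\mathcal E$ with $\mathcal E=O((x^2+\eps)^R)$.

Fix a small $x_0$ and let $\zeta^\pm(x)=\int_{\pm x_0}^xV\,dy/(y^2+\eps)$. Explicit integration shows that $T=\zeta^--\zeta^+$ has the stated form. Let $\chi$ be a smooth function of $x/\sqrt\eps$ which equals $1$ for $x\le-\sqrt\eps$ and $0$ for $x\ge\sqrt\eps$. The identities hold for
$$\Phi^-=\zeta^-+\sum_{i\ge0}(\chi\mathcal E)\circ g^i,\qquad\Phi^+=\zeta^+-\sum_{i\ge1}((1-\chi)\mathcal E)\circ g^{-i}.$$
On $x\le2\sqrt\eps$ we have $x^2+\eps=O((1+|\zeta^-|)^{-2})$. Each derivative with respect to $(\zeta^-,\eps,q)$ costs a bounded power of $x^2+\eps$. So for large $R$, in the coordinate $\zeta^-$, the map $g$ is the unit translation plus an error which is summable along orbits, together with its derivatives. Hence the iterates and the first sum have derivatives bounded uniformly in $\eps>0$. The same holds for $\zeta^+$ and the second sum. This gives the smooth extension to $\eps=0$ and the last statement.
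\end{proof}

We start from a curve given by Lemma \ref{thick}, with its $k$-thick horseshoe $\Lambda$.

\begin{lem}\label{tower}
For every $J$ there is a space of parameters $q=(t,\eps_1,\dots,\eps_J,\varphi)$, where $t$ lies in an interval and $\eps_j\ge0$ and $\varphi$ are small, with the following smooth objects on it. We write $\eps_{J+1}=\varphi$.
\begin{itemize}
\item[-] A local diffeomorphism $p=p(t,\eps_1)$ into the domain of $\Lambda$, with $\partial_t\theta\ne0$.
\item[-] A tangency map $H$ of rank one, with critical value $\varphi$.
\item[-] Maps $K_2,\dots,K_J$ of rank one. The map $K_j$ depends only on $(t,\eps_1,\dots,\eps_j)$. It sends a point of the $x$-axis to the $y$-axis, and there $\partial_xK_j^x\ne0$ and $\partial_{\eps_j}K_j^x\ne0$.
\item[-] Functions $b_j(t,\eps_1,\dots,\eps_j)>0$ and $b_j'(t,\eps_1,\dots,\eps_{j+1})$, with $\partial_{\eps_{j+1}}b_j'\ne0$.
\end{itemize}
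These objects are realized in the following sense. Let $\delta\to0$ and $\delta^{20}\le\eps_j\le2\delta^3$ for $j\le J$. On the surface defined by
\begin{equation}\label{rel}
\eps_j^{-1/2}b_j+b_j'=m_j,\qquad j=1,\dots,J,
\end{equation}
with integers $m_j$, each of the maps $H$ and $K_j$ agrees with an iterate of $f_p$ up to an error $O(\delta^\infty)$, in the $C^r$ norm in $(x,y,t,\varphi)$.
\end{lem}
The relation \eqref{rel} can be written as $\eps_j=b_j^2/(m_j-b_j')^2$, and the right hand side has $C^r$ norm $O(\delta^3)$. So the first $j$ relations determine $\eps_1,\dots,\eps_j$ as functions of the other coordinates, with $C^r$ norm $O(\delta^3)$. In particular $(t,\varphi)$ are coordinates on the surface.
\begin{proof}
We use induction on $J$, starting from the tangency map of $P$. Let $H$ be the current tangency map, and fix a large $i$. By (R1), $G=f^i\circ H$ has a non-degenerate saddle-node near $a=\frac14$, $\xi=\frac12$. Let $\gamma$ parametrize its center manifold, and let $\pi$ be the projection along the strong stable foliation. Both are smooth, including in the parameters \cite{HPS}. By the preparation theorem, the quotient map has the form in Lemma \ref{fatou}, with a new parameter $\eps$ in place of $\varphi$. At the first stage the saddle-node curve is $C^1$ close to the tangency curve, so $\partial_t\theta\ne0$.

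Extend $\Phi=\Phi^-\circ\pi$ and $\Gamma=\gamma\circ(\Phi^+)^{-1}$ by the equations $\Phi\circ G=\Phi+1$ and $G(\Gamma(\zeta))=\Gamma(\zeta+1)$. For bounded $m-T$,
$$G^m=\Gamma(\Phi+m-T)+O(\delta^\infty),$$
because the transversal contraction is exponential in $m\asymp\eps^{-1/2}$. By the polynomial bounds in Lemma \ref{fatou}, this remains true when $G$ is changed by $O(\delta^\infty)$.

On the segment $|\xi|<\frac12$ of the $x$-axis, $\Phi$ has a non-degenerate minimum near $\xi=0$, with $\partial_y\Phi\ne0$. It takes the value $\min\Phi+1$ at a regular point near $\xi=\frac14$. By (R3), the curve $\Gamma$ crosses $W^s(P)$ transversally at some $\zeta_0$. A fixed iterate takes this crossing to the $y$-axis. Let $\tilde\Gamma$ be the image curve. Introduce a free parameter $\psi$ near $\zeta_0-\min\Phi$, and put
$$H_{\rm new}=\tilde\Gamma(\Phi+\psi),\qquad K=\tilde\Gamma(\Phi+\psi-1),$$
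near the minimum and near the regular point respectively. Both maps are realized when $T+\psi$ is an integer. This is the new relation \eqref{rel}. Finally replace $\psi$ by the critical value $\varphi$ of $H_{\rm new}$. At the next stage $\varphi$ is replaced by the next $\eps_j$, and $K$ becomes $K_j$.
\end{proof}

\subsection{The first system}

The realized values of $\eps_j$ are spaced by about $\eps_j^{3/2}$. So one virtual parameter gives only a limited gain in precision, and we use $32$ of them for each critical passage.

\begin{prop}\label{first}
Let $k\ge k_0$. Arbitrarily near the tangency curve there are a $k$-thick horseshoe $\Lambda$ and a number $M$, such that for all large $n$ there is a $(k,\Lambda)$-system of order $n$, transversality $M$ and error $o(1)$.
\end{prop}
\begin{proof}
Let $\delta=e^{-n/22}$. The fold $\Phi_i$ will be a chain of $F_i/(2\log\frac1\delta)=11F_i/n$ links. These numbers are integers independent of $n$, and their sum $I$ is at most $k^4$. Number the links by $l=1,\dots,I$. Apply Lemma \ref{tower} with $J=32I+1$. Divide $\{2,\dots,J\}$ into $32$ consecutive groups of $I$ indices, and let $j(s,l)$ be the $l$-th index in the $s$-th group.

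\medskip
\emph{Step 1: adjustable branches.} Let $\kappa(q)=y_B\,\partial_yH^x\ne0$, evaluated at the critical point of $H$. Let $B'$ be a transition like $B$ which starts on the half-axis of the sign of $\kappa$. For a large fixed $m$ put
$$\Omega_l=f^m\circ K_{j(32,l)}\circ\dots\circ f^m\circ K_{j(1,l)}\circ f^m\circ B'.$$
This map sends a small interval of the $x$-axis, almost affinely, onto an almost horizontal curve across $\cR$. Consider a graph $x=h(y,p)$ in $\cR$, bounded as in Lemma \ref{branch}, and let $x_l(q)$ be the point of the axis which $\Omega_l$ sends to it. We claim that for each $s$ the matrix
$$\mathcal M_s=\bigl(\partial\log|x_l|/\partial\eps_{j(s,l')}\bigr)_{l,l'}$$
has a bounded inverse, uniformly in the graphs. Indeed, pulling a curve back by $f^m$ divides its $x$-coordinate by $\mu^m$. So the pull-back of the graph to the domain of $K_{j(s,l)}$ is $C^1$ close to $\{K^x_{j(s,l)}=0\}$, including in the parameters. The maps in earlier groups do not depend on the variables of group $s$. Hence, as $m\to\infty$, $\mu^{sm}\mathcal M_s$ tends to a triangular matrix with non-zero diagonal.

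By Lemma \ref{game}(b), fix points $\bar x_l$ whose images under $\Omega_l$ are very good, at $q=(t_0,0,\dots,0)$, where $\theta(t_0)$ is irrational.

\medskip
\emph{Step 2: critical values on the leaves.} For large $i,i'$ the map $f^{i'}\circ H\circ f^i\circ B$ has rank one and a non-degenerate critical point near $x_B$. Its critical value has height $O(\lambda^{i'})$ and abscissa
\begin{equation}\label{tip}
\mu^{i'}\bigl(\varphi+\lambda^i(\kappa(q)+O(\mu^{-i}))\bigr).
\end{equation}
Let $i_0\to\infty$. Since $\theta(t_0)$ is irrational, there are $i_l\in[i_0,i_0+\sqrt{i_0}]$ and $i_l'$, with $|i_l'-i_{l'}'|\to\infty$ for $l\ne l'$, such that \eqref{tip} equals $\bar x_l+o(1)$ at $(t_0,0,\dots,0)$. Denote these maps by $\Xi_l$, their critical points by $c_l(q)$, and the abscissas \eqref{tip} by $v_l(q)$. We have $i_l'=\theta i_l+O(1)$. So, for $\varphi=0$, $t-t_0=O(1/i_0)$ and sufficiently small $\eps_j$,
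\begin{equation}\label{speed}
\begin{gathered}
\partial_t\log|v_l|=-i_0\log\mu\;\partial_t\theta\,(1+o(1)),\qquad\partial_\varphi v_l=\mu^{i_l'}(1+o(1)),\\
\partial_{\eps_j}\log|v_l|=\partial_{\eps_j}\log|\kappa|+o(1)\qquad(j\ge2).
\end{gathered}
\end{equation}
Let $z_l(q)\in\cR$ be the critical value of $\Omega_l\circ\Xi_l$. On an interval around $t_0$, whose length is a small multiple of $1/i_0$, the $z_l$ are tests, and this interval is good.

Fix a large $i_0$. From now on only $\delta$ varies. Put $\delta_s=\delta^{3+(s-1)/2}$. Set $\varphi=0$ and $\eps_1=\delta^3$, and set $\eps_j=\delta_s$ for $j$ in the $s$-th group. The interval is still good. By Lemma \ref{game}(b), there is a value of $t$ for which every $z_l$ lies on a leaf. Call this parameter $\bar q$, and choose return branches $W_l=(X_l,Y_l)$ of width $\delta^4$ for these leaves. The links are
$$\Psi_l=f^{j_l}\circ W_l\circ\Omega_l\circ\Xi_l .$$
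If $l$ is not the last link of its chain, take $\mu^{j_l}\asymp\delta^{-4}$ and the target $x_l^*=c_{l+1}(q)+\delta^{10}$. If it is the last, take $\mu^{j_l}\asymp\delta^{-15}$, and as target take a point of the $x$-axis which is very good at $p(\bar q)$, below a fixed scale. Let $Z_l(q)$ be the signed horizontal distance from $z_l(q)$ to the graph $\{\mu^{j_l}X_l=x_l^*\}$. Then $Z=(Z_l)$ has bounded $C^2$ norm, and $Z(\bar q)=O(\delta^4)$.

\medskip
\emph{Step 3: tuning.} Up to small errors, $dZ_l$ is a non-zero multiple of $d\log|v_l/x_l|$. Consider the columns of $t$ and of the $s$-th group. By \eqref{speed}, the first is almost proportional to $(1,\dots,1)$, and the others form the matrix $-\mathcal M_s+o(1)$ modulo $(1,\dots,1)$. So the derivative of $Z$ in these variables has a bounded right inverse.

Impose the first relation \eqref{rel} by moving $\eps_1$ by $O(\eps_1^{3/2})$. Then still $Z=O(\delta\delta_1)$. Suppose that the relations hold for all indices before the $s$-th group, and that $Z=O(\delta\delta_s)$. Move $t$ and the variables of the $s$-th group by $O(\delta\delta_s)$, so as to cancel $Z$ to first order. Keeping the earlier relations changes the earlier variables by $O(\delta^3\cdot\delta\delta_s)$. Now impose the relations of the $s$-th group in increasing order. Each of them costs a move $O(\delta_s^{3/2})$. Afterwards
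$$Z=O(\delta^{3/2}\delta_s)=O(\delta\delta_{s+1}).$$
After $32$ groups we have a point $(t_1,\eps_1,\dots,\eps_J,0)$ on a surface \eqref{rel} at which $Z=O(\delta^{20})$. On this surface the links are iterates of $f_p$, up to $O(\delta^\infty)$.

\medskip
\emph{Step 4: the system.} On the surface use the parameter $u=\delta^{-19}(t-t_1,\varphi)$, with $|u|\le1$. By \eqref{rel}, $|\partial\eps_1/\partial\varphi|\asymp\prod\eps_j^{3/2}$. So $u\mapsto p$ is an embedding, with small derivatives, whose Jacobian is constant up to a bounded factor.

Around $(c_l,0)$ take a box with horizontal scale $\delta^{10}$, and with the vertical scale $\asymp\delta^{20}$ which normalizes the fold. For $|u|\le1$, its images under $\Omega_l\circ\Xi_l$ lie in a set of diameter $O(\delta^{19})$. By Lemma \ref{branch}, $X_l$ is affine on this set up to a relative error $O(\delta^{15})$. Also $\Psi_l^y=O(\delta^{40})$. Hence $\Psi_l$ is an $O(\delta)$-fold, of amplitude $\asymp\mu^{j_l}\delta^{16}$.

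A link which is not last, read in the next box, is $(1,0)+O(\delta)$ in $C^r$ and has amplitude $\asymp\delta^2$. A last link has amplitude $\asymp\delta$, and at $u=0$ its tip is within $O(\delta)$ of its target. By Lemma \ref{chain}, the chains are $O(\delta)$-folds of amplitude $\asymp\delta^{-1}e^{-F_i}$.

The derivative of the tip of a chain is $(\ell,0)+O(\delta)$. Here $\ell$ is a multiple of $dZ_l$, for the last link $l$, and its norm is bounded above and below. By \eqref{speed}, the ratio of its two coefficients is $\asymp\mu^{i_l'}/i_0$. So these forms are pairwise independent, with a bound $M$ which does not depend on $\delta$. The targets are very good, so a disc of small fixed radius around $u=0$ is good. By Lemma \ref{game}(b) it contains a good disc of radius $e^{-n}$, on which we have the required system.
\end{proof}

\section{The dimension of the Newhouse set}

\begin{prop}\label{dim}
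If $n$ is large and $\beta$ is small, then the parameter domain of a $(k,\Lambda)$-system contains a Cantor set of Newhouse parameters of Hausdorff dimension at least $2-\epsilon_k$, where $\epsilon_k\to0$ as $k\to\infty$.
\end{prop}
\begin{proof}
Apply Proposition \ref{main} indefinitely, with $k'=k$, $\Lambda'=\Lambda$ and $a=0$. We get an infinite tree of nested compact sets in the parameter plane. By (3), a parameter in its limit set has a sink for each stage. These sinks spend arbitrarily long consecutive times in the linearizing chart, so infinitely many of them are distinct.

Distribute a unit mass by sharing it equally among the children at each step. Consider a set in the tree with $m$ free steps above it. By (2), its diameter is $O(Q^{-m})$. A free step multiplies the ratio of mass to area, measured in the current coordinate, by at most $100$. A forced step, together with the distortion of the new embedding if it ends a stage, multiplies this ratio by at most $e^{CN}$, where $C$ is independent of $k$. By (1), it follows at least $kN/\log Q$ free steps. So the ratio of mass to area is $O(Q^{\epsilon_km})$, where
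$$\epsilon_k=\frac{\log100}{\log Q}+\frac Ck .$$
Given a ball of radius $\rho$, let $m$ be minimal with $Q^{-m}\le\rho$. The sets produced by the $m$-th free step are disjoint and cover the limit set. Those which meet the ball lie in a ball of radius $O(\rho)$. So the mass of the ball is $O(\rho^{2-\epsilon_k})$, and the mass distribution principle applies.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
Let $d=2$, and let $U$ be a neighborhood of the given parameter. Apply Lemma \ref{red} inside $U$. The sinks of an iterate are sinks of the original map. By Proposition \ref{first}, for every $k\ge k_0$ the set $U$ contains systems of arbitrarily large order and arbitrarily small error. By Proposition \ref{dim}, $\dim_H(NH\cap U)\ge2-\epsilon_k$ for all such $k$. Hence the dimension is $2$.

The hypotheses are open along the tangency curve. So we can choose these Cantor sets, one for each $k$, in pairwise disjoint open discs. Remove a countable dense subset from each of them. What remains of each is homeomorphic to $\R\setminus\mathbb Q$. Their union is a countable topological sum, so it is homeomorphic to $\R\setminus\mathbb Q$ as well, and its dimension is $2$.

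Let $d>2$. The hypotheses hold on an open set of parallel two-dimensional slices. For $s<2$, the Newhouse set of each slice has positive $s$-dimensional Hausdorff measure. By the slicing inequality \cite[Theorem 7.7]{Ma}, the upper integral of these measures is at most a constant times the $(s+d-2)$-dimensional measure of $NH\cap U$. So the dimension is $d$.
\end{proof}

\begin{proof}[Proof of Theorem C]
For small $b>0$, the fixed point of the H\'enon map near $(-2,-2)$ has a quadratic homoclinic tangency along an analytic curve $a=a(b)$, with $a(b)\to2$ as $b\to0$. This tangency unfolds with non-zero speed in $a$, see \cite[Section 6]{BMP} and \cite[Section 1]{BDS}. The Jacobian is $b$, so it varies along the curve. Since $\mu\to4$ and $\lambda\to0$, the number $\theta$ is irrational for arbitrarily small values of $b$, and there the saddle is non-resonant. Theorem A applies at these parameters. It also applies to the space of polynomial maps, whose elements near a H\'enon map are diffeomorphisms on a large disc.
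\end{proof}

\end{document}
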